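\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\US}{u_{\mathrm{st}}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[The Stokes conjecture in dimension three]{Unique blow-ups at stagnation points and the Stokes conjecture in dimension three without topological assumptions}
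\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R35, 35B65, 76B15}

\begin{document}

\begin{abstract}
Stokes predicted in 1880 that a steady gravity wave has a corner of $120^\circ$ at a stagnation point. V\u{a}rv\u{a}ruc\u{a} and Weiss [\emph{Acta Math.} 206 (2011)] posed the underlying free boundary problem in every dimension $n\ge2$. They confirmed the prediction for $n=2$, assuming a gradient bound and finitely many air components. Du, Yang, and Zhang [arXiv:2611.24046] showed that planar variational solutions need no such bound as a hypothesis.

We make no assumption on the topology or the shape of the fluid region. In every dimension we prove that, outside a set of Hausdorff dimension at most $n-3$, each stagnation point has a unique blow-up, attained at a power rate. It is either a $120^\circ$ wedge or a full-density profile $\rho^N|\sin N\theta|$ with integer $N$. The bound $n-3$ is optimal. For $n\le3$ we show that in the second case the solution is the modulus of a harmonic function in cones at the point, which is impossible for weak solutions. For these the Stokes conjecture therefore holds outside a set of dimension zero in $\R^3$, and everywhere in the plane. For $n\ge3$ we keep the usual gradient bound as a hypothesis.
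\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We first recall the Stokes conjecture and then describe what the geometric approach has achieved, in the plane and in higher dimensions.

\subsection{The water wave problem and the Stokes conjecture}

The stream function of a steady irrotational gravity wave is harmonic in the fluid and obeys Bernoulli's law on the free surface. Normalize gravity and let $x_n$ be the depth below the level at which the fluid comes to rest. One obtains, with $n=2$,
\begin{equation}\label{eq:problem}
\Delta u=0\quad\text{in }\Omega\cap\{u>0\},\qquad
|\nabla u|^2=x_n\quad\text{on }\Omega\cap\partial\{u>0\},
\end{equation}
where $\Omega\subset\R^n$ is a bounded domain meeting $\{x_n=0\}$. Following \cite{VW11}, we study \eqref{eq:problem} for all $n\ge2$. For $n\ge3$ this is the Bernoulli problem with gravity, which differs from the system for three-dimensional traveling waves. We still call $\{u>0\}$ the fluid and $\{u=0\}$ the air.

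Write $x=(y,\rho\cos\theta,\rho\sin\theta)$ with $y\in\R^{n-2}$. The \emph{Stokes wedge} is
\[
\US=\frac{\sqrt2}{3}\,\rho^{3/2}\sin\frac32\Bigl(\theta-\frac\pi6\Bigr)
\quad\text{for }\frac\pi6<\theta<\frac{5\pi}6,\qquad \US=0\quad\text{elsewhere}.
\]
Stokes \cite{St80} conjectured that this profile describes a wave at a crest where the velocity vanishes. Amick, Fraenkel, and Toland \cite{AFT82} and Plotnikov \cite{P82} proved this for isolated crests of symmetric monotone waves. Their method rests on conformal mapping and is confined to the plane.

\subsection{The geometric approach to the Stokes conjecture}

V\u{a}rv\u{a}ruc\u{a} and Weiss \cite{VW11} work in the physical variables, with the following notion of solution. We write $\chi=\chi_{\{u>0\}}$ and $T(f)=|\nabla f|^2I-2\nabla f\otimes\nabla f$.

\begin{definition}[Variational solution, {\cite[Definition 3.1]{VW11}}]
A nonnegative function $u\in W^{1,2}_{\loc}(\Omega)\cap C^0(\Omega)\cap C^2(\{u>0\})$ which vanishes on $\{x_n\le0\}$ is a \emph{variational solution} of \eqref{eq:problem} if
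\begin{equation}\label{eq:stat}
\int_\Omega T(u):DX+\chi\diver(x_nX)=0\qquad\text{for all }X\in C^1_c(\Omega;\R^n).
\end{equation}
\end{definition}

The set of \emph{stagnation points} is $\mathcal S^u=\Omega\cap\partial\{u>0\}\cap\{x_n=0\}$. At $x^0\in\mathcal S^u$ one studies the rescalings $u_r(x)=r^{-3/2}u(x^0+rx)$. They are precompact under the growth bound
\begin{equation}\label{eq:growth}
|\nabla u|^2\le C_0x_n^+\qquad\text{locally in }\Omega .
\end{equation}
The point $x^0$ has \emph{full density} if $\chi_{\{u_r>0\}}\to\chi_{\{x_n>0\}}$ in $L^1_{\loc}$.

Let $\Gamma=\Omega\cap\partial\{u>0\}\cap\{x_n>0\}$. Its regular part $\Gamma_{\mathrm{reg}}$ consists of the points near which $\Gamma$ is a $C^{2,\alpha}$ hypersurface, with the fluid on one side, on which \eqref{eq:problem} holds classically. The \emph{weak solutions} of \cite{VW11,DYZ26} satisfy
\begin{equation}\label{eq:weak}
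\mathcal H^{n-1}(\Gamma\setminus\Gamma_{\mathrm{reg}})=0,
\end{equation}
and under \eqref{eq:growth} they are variational \cite[Lemma 3.4]{VW11}. In this paper a weak solution is a variational solution satisfying \eqref{eq:weak}.

The strongest planar result is due to Du, Yang, and Zhang. It builds on \cite{VW11} and on the Hopf differential method of \cite{DHN26}.

\begin{theorem}[{\cite[Theorems I and II]{DYZ26}}]\label{thm:DYZ}
Let $n=2$ and let $u$ be a variational solution. Then \eqref{eq:growth} holds, and each stagnation point either has full density or satisfies $u_r\to\US$. If \eqref{eq:weak} holds and $\{u=0\}$ has locally finitely many components, full density does not occur. If in addition $\Gamma=\Gamma_{\mathrm{reg}}$, the free boundary near each stagnation point consists of two $C^1$ graphs.
\end{theorem}

Infinitely many air bubbles accumulating at a full-density point are not excluded by this theorem. That scenario was raised in \cite[Introduction]{VW11} and is described as open in \cite{Wa26}.

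Much less is known for $n\ge3$. Under \eqref{eq:growth}, the blow-up limits are homogeneous, and the points with nonzero blow-up form a set of dimension at most $n-2$ \cite{VW11}. Points of zero density were excluded by Du, Pu, and Yang \cite{DPY26}, after the planar result of McCurdy \cite{McC25}. The analysis of full-density points in \cite{VW11} is planar in two respects. First, the profile is identified through the concentration compactness theorem of Evans and M\"uller \cite{EM94}; see \cite{KW25} for the corresponding difficulty in higher dimensions. Second, the profile is excluded because a connected set of air has a long boundary. In $\R^3$, a connected network of thin tubes can have arbitrarily small surface area. So that argument fails even if the air is connected.

\section{Main results and ideas of the proof}

\subsection{Main results}

From now on $u$ is a variational solution of \eqref{eq:problem}, and \emph{if $n\ge3$ we assume \eqref{eq:growth}}. For $n=2$ this bound is supplied by Theorem~\ref{thm:DYZ}. Our first result extends the blow-up alternative to all dimensions and adds a rate.

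\begin{maintheorem}[Unique blow-ups outside codimension three]\label{thm:I}
Let $n\ge2$. There is a set $\mathcal E^u\subset\mathcal S^u$ with $\dim_{\mathcal H}\mathcal E^u\le n-3$, empty if $n=2$, with the following property. At each $x^0\in\mathcal S^u\setminus\mathcal E^u$, after a rotation of the horizontal variables, one of two alternatives holds as $r\to0^+$, with some $\gamma>0$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\|u_r-\US\|_{L^2(B_1)}=O(r^\gamma)$, and $\chi_{\{u_r>0\}}\to\chi_{\{\US>0\}}$ in $L^1_{\loc}(\R^n)$.
\item The point has full density, and there are an integer $N\ge2$ and $a>0$ such that
\[
\bigl\|r^{-N}u(x^0+r\,\cdot)-a\rho^N|\sin N\theta|\bigr\|_{L^2(B_1\cap\{x_n>0\})}=O(r^\gamma).
\]
\end{enumerate}
\end{maintheorem}

The second result shows that alternative (b) cannot be produced by air bubbles or air tubes.

\begin{maintheorem}[Stokes conjecture without topological assumptions]\label{thm:II}
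Let $n\in\{2,3\}$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let \textup{(b)} hold at $x^0$. For every $\kappa>0$ there is $r>0$ such that
\[
u=|H|\qquad\text{in }B_r(x^0)\cap\{x_n>\kappa|x-x^0|\},
\]
where $H$ is harmonic and has no critical points. If $\kappa$ is small, $H$ changes sign.
\item If \eqref{eq:weak} holds, then \textup{(b)} never occurs. Thus the Stokes asymptotic \textup{(a)} holds outside a set of Hausdorff dimension zero if $n=3$, and at every stagnation point if $n=2$.
\item Let $n=2$ and let \textup{(a)} hold at $x^0$. Near $x^0$ the free boundary consists of two graphs which are $C^{1,\gamma'}$ up to $x^0$ for some $\gamma'>0$, with slopes $\mp1/\sqrt3$ there. In particular, under \eqref{eq:weak} the set $\mathcal S^u$ is locally finite.
\end{enumerate}
\end{maintheorem}

For $n=2$, parts (ii) and (iii) remove from Theorem~\ref{thm:DYZ} both the finite component hypothesis and the hypothesis $\Gamma=\Gamma_{\mathrm{reg}}$.

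\begin{remark}[The dimension $n-3$ is optimal]
Take the spherical cap about $e_3$ in $S^2$ whose first Dirichlet eigenvalue is $15/4$. It is smaller than a hemisphere. The $3/2$-homogeneous extension of its eigenfunction is harmonic, and on the boundary cone its squared gradient is a constant multiple of $x_3$. After normalization we get a weak solution in $\R^3$ which satisfies \eqref{eq:growth}, and neither (a) nor (b) holds at its vertex. Adding $n-3$ variables gives an exceptional set of dimension $n-3$.
\end{remark}

\begin{remark}[Hypothesis \eqref{eq:weak} cannot be dropped]
Let $n=2$ and $N\ge2$. The Cauchy--Kovalevskaya theorem gives a harmonic function $H$ near $0$ which vanishes on the curve $x_2=x_1^{2N-2}$ and has upward normal derivative $x_1^{N-1}$ there. Then $H=N^{-1}\rho^N\sin N\theta+O(\rho^{N+1})$. Put $u=|H|$ above the curve and $u=0$ below it. Since $T(|H|)=T(H)$ almost everywhere, $u$ is a variational solution, and (b) holds at $0$.
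\end{remark}

\begin{remark}[What is not proved]
We do not prove Theorem~\ref{thm:II} for $n\ge4$, because Lemmas~\ref{lem:noair} and~\ref{lem:sphere} use the potential theory of $\R^3$. For $n=3$, we do not know whether the zero-dimensional set $\mathcal E^u$ of a weak solution can contain full-density points.
\end{remark}

\subsection{Ideas of the proof}

Theorem~\ref{thm:I} rests on Proposition~\ref{prop:quad}. It bounds the excess of the Weiss energy by the \emph{square} of the $L^2$ norms of $\nabla_yu$ and $\rho u_\rho-Nu$. Its proof uses explicit test fields built from the oscillator $f''+N^2f=0$, and needs no regularity of the free boundary. If $n-1$ points of equal density span an $(n-2)$-plane, those norms are controlled by the energy drops at the points. The energy then decays by a fixed factor at one of them. So at each scale the points without decay lie near an $(n-3)$-plane, and a covering argument concludes. The use of spanning points comes from quantitative stratification \cite{CN13,NV17}, and the alternative between decay and a thin singular set goes back to Simon \cite{Si93}.

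For Theorem~\ref{thm:II}, consider a nodal half plane of the profile in (b). It might be imitated by a layer of small air holes, as in the hollow vortex arrays of \cite{BSS76}. We measure the layer by the energy $E$ of the derivatives of $u$ tangential to the level sets of a well chosen harmonic function. After normalization, $E$ converges to a measure on the half plane which satisfies a balance of forces. This balance says that the relative size of $E$ cannot decrease toward the stagnation point. By Theorem~\ref{thm:I} it decreases at a power rate, so $E=0$. A conservation law for a normalized tilt measure, and a weak type estimate like the one in Lemma~\ref{lem:air}, also appear in Bi's proof of the uniqueness of Scherk's surface \cite{Bi26}.

The main difficulty is that $E$ has no a priori lower bound, so every error must be small compared with $E$ itself. Section~\ref{sec:sheet} provides such estimates. It also shows that the weighted volume of air is essentially at most $2E$. The value of this constant is used to prevent a force from acting along the edge of the half plane.

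\section{Variational identities and monotonicity formulas}\label{sec:prelim}

We write $\mu=\Delta u$ and $m=x_n^+(1-\chi)$.

\begin{lemma}\label{lem:basic}
The following hold wherever \eqref{eq:growth} is valid with constant $C_0$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $u$ is harmonic in $\{u>0\}$, $\mu$ is a nonnegative measure, and $\int\zeta|\nabla u|^2+u\nabla u\cdot\nabla\zeta=0$ for $\zeta\in C^1_c$.
\item $\sqrt{x_n}\,|D\chi|\le\sqrt{C_0}\,\mu$ in $\{x_n>0\}$.
\item If $z\in\overline{\{u>0\}}$, then $\int_{B_r(z)}\sqrt{x_n^+}\,\chi\ge cr^{n+1/2}$. If also $r\le z_n/2$, then $\int_{B_r(z)}\chi\ge cr^n$. Here $c=c(n,C_0)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) see \cite[Section 3]{VW11}, and for (ii) see \cite[Lemmas 3.4--3.5]{DPY26}. Part (iii) is the argument of \cite{DPY26} with an arbitrary center. Let $V(s)=\int_{B_s(z)}\sqrt{x_n^+}\chi>0$. For almost every $s$, the divergence theorem gives $\mu(B_s(z))\le\sqrt{C_0}V'(s)$. By (ii), the perimeter of $B_s(z)\cap\{u>0\}$ with weight $\sqrt{x_n}$ is then at most $(1+C_0)V'(s)$. The weighted isoperimetric inequality \cite[Theorem 1.3]{CRS16} bounds this perimeter below by $cV^{1-1/(n+1/2)}$, and we integrate. If $r\le z_n/2$, the weight is comparable to a constant and we use the ordinary isoperimetric inequality.
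\end{proof}

For a compactly supported vector field $X$ and function $\zeta$, set
\begin{equation}\label{eq:q}
A=(\diver X+2\zeta)I-DX-DX^{T},\qquad
q(f)=\int A\nabla f\cdot\nabla f+2f\,\nabla f\cdot\nabla\zeta .
\end{equation}
Integration by parts gives
\begin{equation}\label{eq:qsmooth}
q(f)=2\int\Delta f\,(X\cdot\nabla f-\zeta f)\qquad\text{for smooth }f,
\end{equation}
while \eqref{eq:stat} and Lemma~\ref{lem:basic}(i) give
\begin{equation}\label{eq:qu}
q(u)=-\int\chi\diver(x_nX)=\int_{\{x_n>0\}}(1-\chi)\diver(x_nX).
\end{equation}

We next recall the monotonicity and frequency formulas of \cite{VW11}. It is convenient to let the homogeneity vary, as in \cite{GP09}. For $p\in\{x_n=0\}$ and $N\ge3/2$, put $k=n-2+2N$ and
\begin{gather*}
I(r)=\int_{\partial B_r(p)}u^2,\qquad M(r)=\int_{B_r(p)}m,\qquad R_pu=(x-p)\cdot\nabla u-Nu,\\
W_N(p,r)=r^{-k}\Bigl(\int_{B_r(p)}|\nabla u|^2-M(r)-\frac Nr I(r)\Bigr).
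\end{gather*}
With $\mathcal D(r)=\int_{B_r(p)}|\nabla u|^2$, radial test functions in \eqref{eq:qu} give, for almost every $r$,
\[
r(\mathcal D-M)'=(n-2)(\mathcal D-M)-3M+2r\int_{\partial B_r(p)}(\partial_ru)^2,\qquad
\mathcal D=\int_{\partial B_r(p)}u\,\partial_ru .
\]
Therefore
\begin{equation}\label{eq:mono}
\frac{d}{dr}W_N(p,r)=2r^{-k-2}\int_{\partial B_r(p)}(R_pu)^2+(2N-3)r^{-k-1}M(r)\ge0 .
\end{equation}

Let $p\in\mathcal S^u$. By \cite[Lemmas 4.1--4.2]{VW11} and Lemma~\ref{lem:basic}(ii), along subsequences $u_r$ converges, locally uniformly and in $W^{1,2}_{\loc}$, to a $3/2$-homogeneous function $u_0$, and $\chi_{\{u_r>0\}}\to\chi_0$ in $L^1_{\loc}$. Moreover,
\begin{equation}\label{eq:limit}
\diver T(u_0)+x_n\nabla\chi_0=0,\qquad W_{3/2}(p,0+)=-\int_{B_1}x_n^+(1-\chi_0).
\end{equation}
So $p$ has full density exactly when $W_{3/2}(p,0+)=0$. At such a point we use the frequency $F(p,r)=r(\mathcal D-M)/I$, and we put $h_N=r^{-k-1}I$. Then $W_N=(F-N)h_N$.

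\begin{lemma}\label{lem:freq}
Let $p$ have full density. Then $F(p,\cdot)$ is nondecreasing and $N:=F(p,0+)\ge3/2$. For this $N$, the function $h_N$ is nondecreasing, $W_N(p,0+)=0$, and
\begin{equation}\label{eq:slow}
h_N(2r)/h_N(r)\to1,\qquad rM(r)/I(r)\to0\qquad\text{as }r\to0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $F\ge3/2$ because $W_{3/2}\ge0$. Let $V=rM/I$. For fixed $r$, apply \eqref{eq:mono} with $F(p,r)$ in place of $N$. For this value $\int_{\partial B_r(p)}uR_pu=rM$, so the Cauchy--Schwarz inequality gives $F'\ge2V^2/r$. Hence $\int_r^{2r}V\,ds/s\to0$. The claims on $h_N$ and $W_N$ follow from $r(\log h_N)'=2(F-N+V)$. Finally, $V(r)\le C\int_r^{2r}V\,ds/s$ for small $r$, because $M$ is nondecreasing.
\end{proof}

Consequently, at a full-density point the functions $v_r=u(p+r\,\cdot)/(r^{1-n}I(r))^{1/2}$ are bounded in $W^{1,2}_{\loc}(\R^n)$ as $r\to0$. Their weak limits are nonzero, by compactness of the trace on $\partial B_1$.

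We put $\Theta(p)=F(p,0+)$ at full-density points and $\Theta(p)=W_{3/2}(p,0+)<0$ at the other stagnation points. Two points whose values of $\Theta$ differ by less than $1$ are thus of the same kind.

\section{Decay of the Weiss energy and proof of Theorem~\ref{thm:I}}

In this section $Ru=\rho u_\rho-Nu$ and $|\nabla'u|^2=|\nabla_yu|^2+(Ru)^2$. Constants may depend on $n$ and $N$.

\subsection{Angular identities}

\begin{lemma}\label{lem:ang}
Let $\eta=\eta(y,\rho)$ be smooth and supported in $\{|y|<3,\ \frac12<\rho<3\}$. Let $\cM f=\xi f_\theta-\beta f$, with $\xi,\beta\in C^\infty([0,\pi])$. Let $b(f)$ be a quadratic form in $(f,f_\theta)$, with smooth coefficients depending on $\theta$, such that
\[
2\int_0^\pi(f_{\theta\theta}+N^2f)\,\cM f\,d\theta=\int_0^\pi b(f)\,d\theta\qquad\text{for }f\in C_c^\infty(0,\pi).
\]
If $u$ is a solution in $B_6$, then
\begin{equation}\label{eq:ang}
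\Bigl|\int\eta\,\bigl(\rho^{-2}b(u)+\rho\chi\,(\xi\sin\theta)'\bigr)\Bigr|
\le C\int|\nabla\eta||\nabla'u||\cM u|+|\eta||\nabla'u|^2,
\end{equation}
where $C$ depends only on $\sup|\xi'+2\beta|$.
\end{lemma}

\begin{proof}
Take $X=\eta\xi\partial_\theta$ and $\zeta=\eta\beta$. Let $f$ be smooth and vanish near $\{x_n\le0\}$. In \eqref{eq:qsmooth} write
\[
\Delta f=\rho^{-2}(f_{\theta\theta}+N^2f)+\rho^{-2}(R+2N)Rf+\Delta_yf .
\]
The operator $\cM$ commutes with $R$ and $\nabla_y$. The adjoint of $R+2N$ with respect to $d\rho/\rho$ is $-R$, and $2\int g\,\cM g\,d\theta=-\int(\xi'+2\beta)g^2\,d\theta$. Hence
\[
q(f)=\int\eta\rho^{-2}b(f)-2\bigl(\rho^{-1}\eta_\rho Rf+\nabla_y\eta\cdot\nabla_yf\bigr)\cM f
+\eta(\xi'+2\beta)\bigl(\rho^{-2}(Rf)^2+|\nabla_yf|^2\bigr).
\]
By approximation in $W^{1,2}$ this holds for $f=u$. Now use \eqref{eq:qu} and $\diver(x_nX)=\eta\rho(\xi\sin\theta)'$.
\end{proof}

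For $\alpha\in\R$ let $S=\sin N(\theta-\alpha)$ and $Gf=Sf_\theta-S'f$, so that $(Gf)_\theta=S(f_{\theta\theta}+N^2f)$. Integration by parts shows that the following choices are admissible, for any smooth $\kappa(\theta)$ and $\xi(\theta)$:
\begin{alignat}{3}
\cM&=\kappa SG,&\qquad\xi&=\kappa S^2,&\qquad b(f)&=-\kappa'(Gf)^2;\label{eq:A}\\
\cM&=N^{-2}S'G,&\xi&=N^{-2}SS',&b(f)&=f_\theta^2-N^2f^2;\label{eq:B}\\
\cM&=\xi\partial_\theta-\tfrac12\xi',&&&b(f)&=-\tfrac12(\xi'''+4N^2\xi')f^2.\label{eq:C}
\end{alignat}

We say that points $p_0,\dots,p_{n-2}\in\{x_n=0\}$ are \emph{$\tau$-spanning at scale $r$} if $|p_i-p_0|\le r$ and each $p_i$, $i\ge1$, has distance at least $\tau r$ from the affine hull of its predecessors. For $n=2$ every single point is spanning.

\begin{lemma}\label{lem:cyl}
Let $p\in\mathcal S^u$ and $r_j\to0$. Suppose that $p=p_0^j,p_1^j,\dots,p_{n-2}^j\in\mathcal S^u$ are $\tau$-spanning at scale $r_j$, and that $\Theta(p_i^j)\to\Theta(p)$. Pass to a subsequence and rotate so that the points $(p_i^j-p)/r_j$ converge to points spanning $\{\rho=0\}$.

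If $p$ does not have full density, then $u_{r_j}\to\US$ and $\chi_{\{u_{r_j}>0\}}\to\chi_{\{\US>0\}}$. If it does, then $N=\Theta(p)$ is an integer and $v_{r_j}\rightharpoonup a\rho^N|\sin N\theta|$ in $\{x_n>0\}$, with $a>0$.
\end{lemma}

We call these limits \emph{cylindrical}.

\begin{proof}
The functions $W_{3/2}$ and $F$ are monotone in the radius and continuous in the center. So for each $K$ we have $W_{3/2}(p_i^j,Kr_j)-\Theta(p_i^j)\to0$ in the first case and $F(p_i^j,Kr_j)-\Theta(p_i^j)\to0$ in the second. By \eqref{eq:mono},
\[
\int_{B_s(p')}(R_{p'}u)^2\le s^{k+2}\bigl(W_N(p',s)-W_N(p',0+)\bigr).
\]
We use this with $p'=p_i^j$, taking $N=3/2$ in the first case and $N=\Theta(p')$ in the second. In the second case the right side equals $(F-N)sI(s)$, which is at most $(F-N)\int_{B_{2s}(p')}u^2$ by subharmonicity. Differences of the operators $R_{p'}$ give the derivatives along the spanned plane. Hence $\nabla'u_{r_j}\to0$, respectively $\nabla'v_{r_j}\to0$, strongly in $L^2_{\loc}$. Every limit has the form $\rho^Ng(\theta)$ with $0\le g\in W_0^{1,2}(0,\pi)$.

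Consider the first case. If $g=0$, then $\chi_0$ is constant in $\{x_n>0\}$ by \eqref{eq:limit}. This contradicts either Lemma~\ref{lem:basic}(iii) or the assumption on $p$. So $g=a\sin\frac32(\theta-\alpha)$ on one interval $(\alpha,\alpha+2\pi/3)$ and $g=0$ elsewhere. By \eqref{eq:limit}, $\chi_0$ is constant on each remaining sector, and on each face $\frac94a^2=(1-\chi_0)\sin\theta$, with the outer value of $\chi_0$. Thus $\chi_0=0$ outside the wedge, $\alpha=\pi/6$, and $a=\sqrt2/3$.

In the second case, apply \eqref{eq:ang} with \eqref{eq:C} and $\xi\in C_c^\infty(0,\pi)$. We may replace $\chi$ by $\chi-1$, and after normalization this term tends to zero by \eqref{eq:slow}. The form $b$ contains no derivative, so weak convergence suffices to obtain $(g^2)'''+4N^2(g^2)'=0$. Since $g\in W_0^{1,2}$, we have $g^2=o(\theta)$ at $0$. Therefore $g^2=a^2\sin^2N\theta$, and $g(\pi)=0$ forces $N$ to be an integer.
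\end{proof}

\subsection{The quadratic estimate}

Let $w_{3/2}$ be the value of $W_{3/2}(0,1)$ for $\US$, and let $w_N=0$ for integers $N\ge2$.

\begin{proposition}\label{prop:quad}
There is $\eps_0>0$ with the following property. Let $u$ be a solution in $B_6$. Suppose that either $N\ge2$ is an integer, or $N=3/2$, $|u-\US|\le\eps_0$, and $\{u>0\}$ lies in the $\eps_0$-neighborhood of $\{\US>0\}$. Then
\[
W_N(0,1)-w_N\le C\eps^2,\qquad\text{where }\eps^2=\int_{B_6}|\nabla'u|^2+(2N-3)m .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: moving the energy away from the edge.} For $\eta\in C_c^\infty(B_6)$ depending only on $(y,\rho)$, let
\[
\cW[\eta]=\int\eta\,(|\nabla u|^2-m)+N\rho^{-1}\eta_\rho u^2 .
\]
For $\psi$ of the same kind, take $X=\psi\rho\partial_\rho$ and $\zeta=N\psi$ in \eqref{eq:qu}. This gives
\[
\int(\rho\psi_\rho+2N\psi)|\nabla u|^2+2\psi|\nabla_yu|^2-2(\nabla\psi\cdot\nabla u)Ru=\int m(\rho\psi_\rho+3\psi).
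\]
Substitute $\rho u_\rho=Ru+Nu$ and integrate the term containing $uRu$ by parts. We find
\begin{equation}\label{eq:move}
\begin{split}
\cW[\rho\psi_\rho+2N\psi]=\int{}&2\rho^{-1}\psi_\rho(Ru)^2+2Ru\,\nabla_y\psi\cdot\nabla_yu\\
&-2\psi|\nabla_yu|^2-(2N-3)\psi m=O(\eps^2).
\end{split}
\end{equation}

Let $\eta_0=\phi(|x|)$, where $\phi$ is smooth, nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\begin{equation}\label{eq:W0}
\cW[\eta_0]=\int_1^2|\phi'(r)|\,r^kW_N(0,r)\,dr .
\end{equation}
Choose $0\le\vartheta\in C_c^\infty(1,2)$ with $\int\vartheta(s)s^{2N-1}ds=1$, and put
\[
\eta_1=\vartheta(\rho)\int_0^\infty\eta_0(y,s)s^{2N-1}ds,\qquad
\psi=\int_0^1(\eta_0-\eta_1)(y,t\rho)\,t^{2N-1}dt .
\]
Then $\psi$ is smooth, is supported in $\{|y|\le2,\rho\le2\}$, and solves $\rho\psi_\rho+2N\psi=\eta_0-\eta_1$. By \eqref{eq:move} and an integration by parts in $\cW[\eta_1]$,
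\begin{equation}\label{eq:W1}
\cW[\eta_0]=\int\eta_1\bigl(\rho^{-2}(u_\theta^2-N^2u^2)-m\bigr)+O(\eps^2).
\end{equation}
Fix a cutoff $\eta$ as in Lemma~\ref{lem:ang} which equals $1$ on the support of $\eta_1$.

\emph{Step 2: integer $N$.} Take $\alpha=0$ and $\kappa=-\theta$. In \eqref{eq:A} and \eqref{eq:B} the function $\xi$ vanishes at $0$ and $\pi$. So $(\xi\sin\theta)'$ has mean zero and is $O(\sin\theta)$, and the term with $\chi$ in \eqref{eq:ang} is $O(\int m)=O(\eps^2)$. With the cutoff $\eta^2$, the choice \eqref{eq:A} gives
\[
\|\eta Gu\|_2^2\le C\eps\|\eta Gu\|_2+C\eps^2,\qquad\text{so}\qquad\|\eta Gu\|_2\le C\eps .
\]
With the cutoff $\eta_1$, the choice \eqref{eq:B} now shows that \eqref{eq:W1} is $O(\eps^2)$. We conclude by \eqref{eq:W0} and monotonicity.

\emph{Step 3: $N=3/2$.} Since $u$ is close to $\US$, we can choose $\alpha$ close to $\pi/6$ so that $Gu$ vanishes at the point $e_n$. In the middle of the wedge the functions $\nabla_yu$ and $x\cdot\nabla u-Nu$ are harmonic. By interior estimates, $\nabla_yu$, $Ru$ and their first derivatives are $O(\eps)$ on
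\[
U=\{|y|\le3,\ \tfrac12\le\rho\le3,\ \tfrac\pi3\le\theta\le\tfrac{2\pi}3\}.
\]
Since $\Delta u=0$, so is $u_{\theta\theta}+N^2u$. Hence $\nabla(\rho^{-N}Gu)=O(\eps)$, and $|Gu|\le C\eps$ on $U$.

Let $\chi_\alpha$ be the indicator of $\{\alpha<\theta<\alpha+2\pi/3\}$. In \eqref{eq:A} and \eqref{eq:B} the function $\xi$ vanishes on both faces of this wedge. So $\chi$ may be replaced by $\chi-\chi_\alpha$ in \eqref{eq:ang}. Choose $\kappa=-1-\theta$ on $[0,\pi/3]$ and $\kappa=1+\pi-\theta$ on $[2\pi/3,\pi]$. On the support of $\eta$, the function $\chi-\chi_\alpha$ vanishes except near the faces. It is nonnegative outside the wedge and nonpositive inside. Therefore
\[
(\chi-\chi_\alpha)(\kappa S^2\sin\theta)'\ge c|S|\,|\chi-\chi_\alpha| .
\]
Also $-\kappa'=1$ on the support of $\eta$ outside $U$. So \eqref{eq:ang} with \eqref{eq:A} and the cutoff $\eta^2$ gives
\begin{equation}\label{eq:coerc}
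\int\eta^2\bigl((Gu)^2+|S|\,|\chi-\chi_\alpha|\bigr)\le C\eps^2 .
\end{equation}

In \eqref{eq:B} we have $\xi'=1-2S^2$, so $\sin\theta-(\xi\sin\theta)'=O(|S|)$. By \eqref{eq:ang} and \eqref{eq:coerc},
\[
\int\eta_1\bigl(\rho^{-2}(u_\theta^2-N^2u^2)+x_n(\chi-\chi_\alpha)\bigr)=O(\eps^2).
\]
Thus $\cW[\eta_0]=\int\eta_1x_n^+(\chi_\alpha-1)+O(\eps^2)$. Since $\int\chi_\alpha\sin\theta\,d\theta=\sqrt3\cos(\alpha-\pi/6)$, the main term is largest at $\alpha=\pi/6$. By \eqref{eq:W1} applied to $\US$, that largest value is the value of $\cW[\eta_0]$ for $\US$. We conclude as in Step 2.
\end{proof}

\subsection{The covering argument}

\begin{lemma}\label{lem:cover}
Let $0<\tau<1/4$ and $T_j\subset\Omega\cap\{x_n=0\}$. Suppose that $T_j$ contains no family which is $\tau$-spanning at scale $\tau^j$. Let $T$ be the set of points that lie in $T_j$ for a set of indices of upper density one. Then $\dim_{\mathcal H}T\le n-3+C(n)/\log(1/\tau)$, and $T=\varnothing$ if $n=2$.
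\end{lemma}

\begin{proof}
For $n=2$ each $T_j$ is empty. Let $n\ge3$. A subset of $T_j$ of diameter at most $\tau^j$ lies within $\tau^{j+1}$ of an $(n-3)$-plane. So it splits into $C\tau^{-(n-3)}$ sets of diameter at most $\tau^{j+1}$. For an arbitrary subset of $\{x_n=0\}$ of that diameter, $C\tau^{-(n-1)}$ sets suffice. Fix $\beta>0$ and sum over the at most $2^J$ sets of indices. The points lying in $T_j$ for at least $(1-\beta)J$ indices $j\le J$ are then covered by $C_{\tau,\Omega}(2C)^J\tau^{-(n-3+2\beta)J}$ sets of diameter at most $\tau^{J+1}$. Each point of $T$ has this property for infinitely many $J$. The bound follows on letting $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:I}]
Let $\mathcal E^u$ be the set where the conclusion fails. It suffices to cover it, for each $\tau$, by countably many sets $T$ as in Lemma~\ref{lem:cover}.

\emph{Step 1: points with no cylindrical blow-up.} Let $p$ be such a point. By Lemma~\ref{lem:cyl} there is an integer $l$ such that no $\tau$-spanning family at a scale below $1/l$ starts at $p$ and consists of stagnation points with $|\Theta-\Theta(p)|<1/l$. Sort these points according to $l$ and $\lfloor l\Theta\rfloor$. Lemma~\ref{lem:cover} applies to each class, with $T_j$ equal to the class for all large $j$.

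Every other stagnation point belongs to $\mathcal S_{3/2}=\{\Theta=w_{3/2}\}$ or to $\mathcal S_N=\{\Theta=N\}$ for an integer $N\ge2$. Fix one of these sets $\mathcal S_N$, and write $\widetilde W=W_N-w_N\ge0$ on it.

\emph{Step 2: decay at one point of each spanning family.} Let $p=p_0,\dots,p_{n-2}\in\mathcal S_N$ be $\tau$-spanning at scale $r$, and take the $y$-directions along their affine hull. If $r$ is below some $r_p>0$, then Proposition~\ref{prop:quad} applies to $r^{-3/2}u(p_i+r\,\cdot)$ for every $i$. For $N=3/2$ this follows by contradiction from Lemmas~\ref{lem:cyl} and~\ref{lem:basic}(iii).

Rescale so that $r=1$. Then $|\nabla'u|\le C_\tau\sum_l|R_{p_l}u|$ on $B_6(p_i)$, and $B_6(p_i)\subset B_8(p_l)$. For $0<\sigma<1$, formula \eqref{eq:mono} gives
\[
\int_{B_8(p_l)}(R_{p_l}u)^2+(2N-3)m\le C\bigl(\widetilde W(p_l,9)-\widetilde W(p_l,\sigma)\bigr)+\sigma\widetilde W(p_l,\sigma).
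\]
Sum the estimates of Proposition~\ref{prop:quad} over $i$, and fix $\sigma=\sigma(n,N,\tau)$ so small that the last term is absorbed. We obtain
\[
\sum_i\widetilde W(p_i,\sigma)\le C\sum_i\bigl(\widetilde W(p_i,9)-\widetilde W(p_i,\sigma)\bigr).
\]
Hence there is $c=c(n,N,\tau)>0$ such that at least one member $p'$ of the family satisfies
\begin{equation}\label{eq:drop}
\widetilde W(p',\sigma r)\le(1-c)\,\widetilde W(p',9r).
\end{equation}

\emph{Step 3: conclusion.} Let $T_j$ be the set of $p'\in\mathcal S_N$ for which $\tau^j<r_{p'}$ and \eqref{eq:drop} fails at $r=\tau^j$. By Step 2, Lemma~\ref{lem:cover} applies. At $p\in\mathcal S_N\setminus T$, inequality \eqref{eq:drop} holds for a set of indices of positive lower density. By monotonicity, $\widetilde W(p,r)\le Cr^{2\gamma}$ for some $\gamma>0$.

By \eqref{eq:mono} and the Cauchy--Schwarz inequality on dyadic intervals, $r^{-N}u(p+r\,\cdot)$ converges at the rate $r^\gamma$ in $L^2(\partial B_1)$, and hence in $L^2(B_1)$. For $N\ge2$ the limit is nonzero, since $h_N\le Cr^{2\gamma}$ would contradict \eqref{eq:slow}. If $p$ has a cylindrical blow-up, the limit is therefore that blow-up, up to a positive factor when $N\ge2$. This proves (a) or (b). The phases converge in (a) because $\chi_0$ was identified in the proof of Lemma~\ref{lem:cyl}.
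\end{proof}

We also record that (b) implies, after decreasing $\gamma$,
\begin{equation}\label{eq:airrate}
\int_{B_r(x^0)}m\le Cr^{k+\gamma}.
\end{equation}
Indeed, (b) and the monotonicity of $h_N$ give $h_N(r)-h_N(0+)\le Cr^{\gamma}$. Now use $rh_N'=2(W_N+r^{-k}M)\ge2r^{-k}M$ and the monotonicity of $M$.

\section{Solutions close to the modulus of a harmonic function}\label{sec:sheet}

In this section $n=3$. We work away from $\{x_3=0\}$ and allow rigid motions, dilations, and multiplication of $u$ by constants. These turn the weight $x_3$ into a positive affine function $Q$. With $Z=\{u=0\}$, we then have
\begin{equation}\label{eq:Q}
|\nabla u|^2\le C_0Q,\qquad\sqrt Q\,|D\chi_Z|\le\sqrt{C_0}\,\mu,\qquad q(u)=\int_Z\diver(QX).
\end{equation}
We now write $m=Q\chi_Z$, and we identify densities with measures.

Throughout, $u$ is defined in $B_2$, a number $\gamma>0$ is fixed, and
\[
\Lambda=Q(0),\qquad|\nabla Q|\le10^{-3}\Lambda,\qquad0<\delta\le\Lambda^{-\gamma},\qquad h=\delta^{1/100}.
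\]
\emph{All statements are for $\Lambda$ large in terms of $C_0$ and $\gamma$}, and constants may depend on these two numbers. No lower bound on $\delta$ is assumed.

\subsection{Two lemmas from potential theory}

The first lemma says that a small amount of air cannot be in equilibrium away from the nodal set.

\begin{lemma}\label{lem:noair}
Let $H$ be harmonic in $B=B_h(x_0)\subset B_2$, with
\[
H\ge h,\qquad\|H\|_{C^2}\le C_1,\qquad|\nabla H|\ge1/C_1,\qquad H|\nabla Q|\le2Q|\nabla H| .
\]
If $\int_B(u-H)^2\le\delta$ and $\Lambda$ is large, also in terms of $C_1$, then $u(x_0)>0$.
\end{lemma}

\begin{proof}
Translate $x_0$ to $0$. A cutoff function gives $\mu(B_{h/2})\le\delta^{1/4}$. The Lipschitz bound gives $\mu(B_r(x))\le C\sqrt\Lambda\,r^2$. So for $b=ch\Lambda^{-1/2}$ with $c$ small, the part of $\mu$ in $B_b(x)$ has Newtonian potential at most $h/4$ at $x$. Note that $b\ge\delta^{1+1/\gamma}$.

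Let $h/4\le t_1<t_2\le h/2$ with $t_2-t_1\ge c_1h$, where $c_1$ depends only on $\gamma$. Let $P$ be the Newtonian potential of $\mu|_{B_{t_2}}$. Then $g=u+P$ is harmonic in $B_{t_2}$ and $\|g-H\|_{L^2}\le C\delta^{1/4}$. So $|g-H|+|\nabla(g-H)|\le h^2$ in $B_{t_3}$, where $t_3=(t_1+t_2)/2$. Put
\[
\mathcal I(t)=\int_{B_{t_2}}\frac{d\mu(z)}{|t-|z||+b},\qquad\text{so that}\qquad P(x)\le\frac h4+C\mathcal I(|x|).
\]
By averaging, there is $t\in(t_1,t_3-b)$ with
\[
\mathcal I(t)\le Ch^{-1}\log(1/b)\,\mu(B_{t_2})\le h^{-2}\mu(B_{t_2}).
\]
Then $u=g-P>0$ on the shell $||x|-t|\le b$, and $\mu$ vanishes there. Since $\int_{\partial B_t}|x-z|^{-4}\le C|t-|z||^{-2}$, Minkowski's inequality gives
\[
\|P\|_{L^2(\partial B_t)}+\|\nabla P\|_{L^2(\partial B_t)}\le C\mathcal I(t).
\]

Let $X=e-\beta x$, with $e=\nabla H(0)/|\nabla H(0)|$ and $\beta=|\nabla Q|/(2Q(0))$. Then $\diver(QX)\le0$ in $B$. Since $u$ is smooth and positive near $\partial B_t$, \eqref{eq:Q} gives
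\[
\int_{B_t}T(u):DX-\int_{\partial B_t}T(u)\frac xt\cdot X\le0 .
\]
Expand this quadratic expression with $u=g-P$. The part quadratic in $g$ vanishes, and the mixed part is $2\int_{B_t}X\cdot\nabla g\,d\mu$. As $P=g$ on the support of $\mu$, the part quadratic in $P$ is
\[
-\beta\int_{B_t}|\nabla P|^2+O(\mathcal I(t)^2)=-\beta\int_{B_t}g\,d\mu+O(\mathcal I(t)^2).
\]
By hypothesis, $2X\cdot\nabla g-\beta g\ge|\nabla H(0)|-Ch$. Therefore
\[
\mu(B_{t_1})\le Ch^{-4}\mu(B_{t_2})^2\le\delta^{1/5}\mu(B_{t_2}).
\]
After a number of such steps depending only on $\gamma$, we reach a radius $t_2$ with $\mu(B_{t_2})\le h^2b$. Then $\mathcal I(0)\le h^2$ and $u(0)=g(0)-P(0)>0$.
\end{proof}

We shall use the following inequality. If $v\ge0$ is Lipschitz and harmonic in $\{v>0\}$, then
\begin{equation}\label{eq:cap}
\sup_{B_r}v\cdot\Delta v(B_r)\le C\int_{B_{2r}}|\nabla v|^2 .
\end{equation}
To see it, let $\bar v$ be the mean of $v$ on $B_{2r}$, so that $\sup_{B_r}v\le C\bar v$. For a cutoff $\eta$ we have $\bar v\int\eta\,d\Delta v=\int\eta(\bar v-v)\,d\Delta v$. Integrate by parts and use Poincar\'e's inequality.

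\begin{lemma}\label{lem:sphere}
For all $C_1,\eps>0$ there is $R\ge2$ with the following property. Let $v\ge0$ in $B_R\subset\R^3$ be harmonic in $\{v>0\}$, with $|\nabla v|\le C_1$, $v\le1/\eps$, and $\Delta v(B_1)\ge1/C_1$. Then for some $t<R$,
\[
v>0\ \text{ on }\partial B_t,\qquad t\int_{\partial B_t}|\nabla v|^2<\eps\int_{B_t}|\nabla v|^2 .
\]
\end{lemma}

\begin{proof}
If a locally uniform limit of such functions satisfies the conclusion, then so do the functions near it. So it suffices to treat $v$ defined on $\R^3$, with $\mu=\Delta v$ and $\mu(\overline{B_1})>0$. Then $v=\sup v-P$, where $P$ is the Newtonian potential of $\mu$. Since $P(0)<\infty$, the numbers $b_j=2^{-j}\mu(B_{2^j})$ are summable. So are $b_j^*=\max_{i\ge j}2^{(j-i)/2}b_i$.

Call $j$ good if $b_j=b_j^*$. Maximizing indices are good, so there are infinitely many good indices. If $j$ is not good, then $b_j^*\le b_{j+1}^*$. Also $b_j\le2b_{j+1}$ for all $j$. Hence the last good index $j\le l$ satisfies $b_j\le2b_l^*$. As $\liminf lb_l^*=0$, there are good indices $j\to\infty$ with $jb_j\to0$.

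For such $j$ let $r=2^{j+1}$, and let $P_1$ be the potential of $\mu|_{B_{4r}}$. Since $j$ is good,
\[
\mu(B_{4r})\le C\mu(B_{r/2}),\qquad|P-P_1|+r|\nabla(P-P_1)|\le Cb_j\quad\text{in }B_{2r}.
\]
Fix a small $\sigma>0$. As in Lemma~\ref{lem:noair}, on $\partial B_t$ we have
\[
P_1\le\frac\sigma2+C\int_{B_{4r}}\frac{d\mu(z)}{|t-|z||+c\sigma}.
\]
The mean of the integral over $t\in(r,2r)$ is at most $C_\sigma jb_j\to0$. So $P_1<\sigma$ on $\partial B_t$ for at least half of these $t$. Moreover,
\[
\int_{\{P_1<\sigma\}}|\nabla P_1|^2=\int_{B_{4r}}\min(P_1,\sigma)\,d\mu\le\sigma\mu(B_{4r}).
\]
Thus for some $t\in(r,2r)$ we have $v>0$ on $\partial B_t$ and $t\int_{\partial B_t}|\nabla v|^2\le C(\sigma+b_j)\mu(B_{t/2})$. By \eqref{eq:cap}, the conclusion holds when $\sigma$ is small and $j$ is large.
\end{proof}

\subsection{The excess and the volume of air}

A \emph{reference function} on $B_t$, $1\le t\le2$, is a harmonic function $H$ with $\|H-x_1\|_{C^{10}(B_t)}\le10^{-3}$. Put
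\[
\lambda=|\nabla H|,\qquad\nu=\nabla H/\lambda,\qquad w=u-|H|,\qquad v=\sgn(H)\,w .
\]
The subscript $T$ denotes the part orthogonal to $\nu$. Note that $\nabla_Tw=\nabla_Tu$. We define the measures
\[
E=|\nabla_Tu|^2,\qquad L=w^2+H^2|\nabla w|^2,\qquad D=E+L+m .
\]
We call $E$ the \emph{tilt}. \emph{Until Proposition~\ref{prop:local} we assume $D(B_t)\le\delta$.} By Lemma~\ref{lem:noair} applied to $\pm H$,
\begin{equation}\label{eq:layer}
Z\cap B_{t-h}\subset\{|H|<3h\}.
\end{equation}
We also have
\begin{equation}\label{eq:cacc}
\int_{B_{t-h}}|\nabla w|^2\le\delta^{1/6},
\end{equation}
and this uses only $\int_{B_t}w^2\le\delta$. Indeed, the mean value inequality on balls of radius $\delta^{1/5}$ gives $u\le C\delta^{1/5}$ on $\{H=0\}\cap B_{t-h/2}$. For a cutoff $\eta$, Lemma~\ref{lem:basic}(i) gives
\[
\int\eta|\nabla w|^2=\frac12\int(u^2-H^2)\Delta\eta+2\int w\,\nabla\eta\cdot\nabla|H|+4\int_{\{H=0\}}\eta\lambda u
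\le Ch^{-2}\sqrt\delta+C\delta^{1/5}.
\]

We write $O^s$ for the $s$-neighborhood of a set $O$.

\begin{lemma}\label{lem:air}
For every Borel set $O\subset B_{t-2h}$ we have $m(O)\le2E(O^h)+\delta^2$.
\end{lemma}

\begin{proof}
Let $s_0=h^2$ and $f=(\partial_\nu u)^2/\lambda^2$. Let $J=f\chi_{\{f>K\}}$, with a large constant $K$ fixed below. In Steps 1 and 2, $O$ is any Borel set with $O':=O^{2s_0}\subset B_{t-h}$.

\emph{Step 1: large normal derivatives.} We claim that
\begin{equation}\label{eq:J}
J(O)\le\tfrac1{10}J(O')+C_2(E+m)(O').
\end{equation}
By \eqref{eq:Q}, $\diver(T(u)-mI)=-m\nabla Q/Q$. With $g=|\nabla_Tu|^2+m$, we have
\[
T(u)-mI=f\,T(H)+O(\sqrt{fg}+g).
\]
The matrix $T(H)$ is smooth, invertible, and divergence free. Hence
\[
\nabla f=\diver F_1+F_2,\qquad|F_1|+|F_2|\le C(\sqrt{fg}+g)\le C\bigl(\sqrt{Kg}+\eps J+\eps^{-1}g\bigr)
\]
for every $\eps\in(0,1)$.

Let $\varphi$ be a standard mollifier and $f^*=\sup_{r\le s_0}f*\varphi_r$. By \eqref{eq:cacc}, $f*\varphi_{s_0}\le C_3$ on $O^{s_0}$. Differentiating $f*\varphi_s$ in $s$ gives, on the same set,
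\[
f^*\le C_3+\sup_{r\le s_0}\Bigl|\int_r^{s_0}\psi_s*(F_1\chi_{O'})\,\frac{ds}s\Bigr|+C\mathbf M(F_2\chi_{O'}).
\]
Here $\psi=(\partial_j(x_i\varphi))_{ij}$ has mean zero, and $\mathbf M$ is the Hardy--Littlewood maximal function. The middle term is a maximal Calder\'on--Zygmund operator. Both operators are bounded on $L^2$ and of weak type $(1,1)$ \cite[Chapter I]{Ste93}. Use the $L^2$ bound for the part of size $\sqrt{Kg}$ and the weak type bound for the rest. This gives
\[
|O^{s_0}\cap\{f^*>C_3+1\}|\le C\eps J(O')+C(K+\eps^{-1})(E+m)(O').
\]
Let $K$ be large. Almost every $x\in O$ with $f(x)>K$ is the center of a ball of radius less than $s_0/4$ on which $f$ has mean $K$. On this ball $f^*\ge cK>C_3+1$. By the Besicovitch covering theorem, $J(O)$ is at most $CK$ times the measure just estimated. Taking $\eps$ small proves \eqref{eq:J}.

\emph{Step 2: covering the air.} We claim that for each $\eps>0$, if $\Lambda$ is large,
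\begin{equation}\label{eq:mstep}
m(O)\le E(O')+C\eps\,(E+m+J)(O'),
\end{equation}
with $C$ independent of $\eps$. Write $\omega=|\nabla u|^2$. At each density point $x\in O$ of $Z$, choose $a=a(x)\le C\delta^{1/3}$ such that $Z$ fills exactly half of $B_a(x)$. The relative isoperimetric inequality and \eqref{eq:Q} give $\mu(B_a(x))\ge c\sqrt\Lambda\,a^2$. Consequently,
\begin{equation}\label{eq:hole}
m(B_a(x))\le Ca\sqrt\Lambda\,\mu(B_a(x)),\qquad\omega(B_{2a}(x))\ge c\Lambda a^3 .
\end{equation}
Let $R$ be given by Lemma~\ref{lem:sphere} for the functions $u(x+a\,\cdot)/(a\sqrt\Lambda)$. We say that $x$ is of the first type if $\sup_{B_{Ra}(x)}u>a\sqrt\Lambda/\eps$, and of the second type otherwise.

The balls $B_{r(x)}(x)$ chosen below have $r(x)\le R'a(x)$, with $R'$ depending on $\eps$. So $r(x)$ is much smaller than $s_0$. Let $U\subset O'$ be the union of all the balls $B_{R'a(x)}(x)$. Vitali's lemma gives $|U|\le C_\eps|Z\cap O'|\le C_\eps\Lambda^{-1}m(O')$. For large $\Lambda$, therefore,
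\begin{equation}\label{eq:U}
\omega(U)\le C(E+m+J)(O').
\end{equation}

Let $x$ be of the first type. By \eqref{eq:hole} and $\omega(B_r)\le C\Lambda r^3$, there is $r=r(x)\in[Ra,R'a]$ with $\omega(B_{10r}(x))\le10^4\omega(B_r(x))$. Choose disjoint balls $B_i$ among the $B_{r(x)}(x)$ such that each of the latter lies in some $5B_i$. If $B_{r(x)}(x)\subset5B_i$, then $a(x)\sqrt\Lambda\le\eps\sup_{5B_i}u$. By \eqref{eq:hole}, the Besicovitch theorem, and \eqref{eq:cap}, the $m$-measure of these points is at most
\[
C\eps\sup_{5B_i}u\cdot\mu(5B_i)\le C\eps\,\omega(10B_i)\le C\eps\,\omega(B_i).
\]
So the points of the first type contribute at most $C\eps\,\omega(U)$.

Cover the points of the second type by balls $B_i=B_{r_i}(x_i)$ from Lemma~\ref{lem:sphere}, with bounded overlap. Take any finite subfamily, order it by decreasing radius, and let $V_i=B_i\setminus\bigcup_{j<i}\overline{B_j}$. Near $\partial V_i$ the function $u$ is smooth and positive. So we may apply \eqref{eq:Q} on $V_i$, with a boundary term, to $X=((x-x_i)\cdot\nu(x_i))\,\nu(x_i)$. Since $T(u):DX\le|\nabla_Tu|^2+Cr_i|\nabla u|^2$, we get
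\[
m(V_i)\le E(V_i)+Cr_i(\omega+m)(V_i)+Cr_i\int_{\partial V_i}|\nabla u|^2 .
\]
The boundary of $V_i$ lies on spheres $\partial B_j$ with $r_j\ge r_i$. Almost every point of such a sphere lies on at most two of these boundaries. So the boundary terms add up to at most
\[
C\sum_jr_j\int_{\partial B_j}|\nabla u|^2\le C\eps\,\omega(U).
\]
The sets $V_i$ are disjoint. Together with \eqref{eq:U}, this proves \eqref{eq:mstep}.

\emph{Step 3: iteration.} Let $\Psi=m+J/(10C_2)$. For small $\eps$, \eqref{eq:J} and \eqref{eq:mstep} give $\Psi(O)\le\frac65E(O')+\frac15\Psi(O')$. Iterate this $\lfloor1/(2h)\rfloor$ times. Since $\Psi(B_{t-h})\le C$, we get
\[
m(O)\le\tfrac32E(O^h)+C5^{-1/(2h)}\le2E(O^h)+\delta^2.\qedhere
\]
\end{proof}

\subsection{The balance of tangential forces}

The remaining estimates all come from one identity.

\begin{lemma}\label{lem:master}
Let $X,\zeta\in C^3_c(B_t)$, let $A$ be as in \eqref{eq:q}, and put $\phi=X\cdot\nabla H-\zeta H$. Then
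\begin{equation}\label{eq:kernel}
\diver(A\nabla H)=-H\Delta\zeta-\Delta\phi .
\end{equation}
If $A\nu\cdot\nu=0$ on $\{H=0\}$, then
\begin{equation}\label{eq:master}
\int A\nabla w\cdot\nabla w-w^2\Delta\zeta+2v\Delta\phi=\int_Z\diver(QX).
\end{equation}
\end{lemma}

\begin{proof}
Polarizing \eqref{eq:qsmooth} gives $q(H,g)=\int g\Delta\phi$ for smooth $g$, which is \eqref{eq:kernel}. Now integrate $q(|H|,w)$ by parts on each side of $\{H=0\}$. The boundary terms contain the factor $A\nu\cdot\nu$ and vanish. So $q(|H|,w)=\int v\Delta\phi$. Since $q(|H|)=q(H)=0$, we have $q(u)=q(w)+2\int v\Delta\phi$.
\end{proof}

For a vector field $Y$ with $Y\cdot\nabla H=0$, let $\diver_TY=\diver Y-\nu\cdot DY\nu$ and
\[
\mathcal F(Y)=\int\bigl(\diver_TY+2Y\cdot\nabla\log\lambda\bigr)|\nabla_Tu|^2+\nabla_Tu\cdot DY\,\nabla_Tu-m\,Y\cdot\nabla\log\frac{\lambda}{\sqrt Q}.
\]
Errors will be measured by
\[
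\cR=\sqrt{\delta L(B_t)}+h\delta .
\]

\begin{lemma}\label{lem:law}
If $Y\in C_c^5(B_{t-h})$ and $Y\cdot\nabla H=0$, then $|\mathcal F(Y)|\le C\|Y\|_{C^5}\cR$.
\end{lemma}

\begin{proof}
Let $\|Y\|_{C^5}=1$, and set
\[
\zeta=-\diver Y-2Y\cdot\nabla\log\lambda,\qquad
X=Y+\frac H\lambda\Bigl(\zeta\nu-\bigl[(DY+DY^T)\nu\bigr]_T\Bigr).
\]
Then $\phi=0$. Differentiating $Y\cdot\nabla H=0$ gives $\nu\cdot DY\nu=-Y\cdot\nabla\log\lambda$. On $\{H=0\}$ we therefore find $\diver X=-2Y\cdot\nabla\log\lambda$ and $A\nu=0$, and for $\xi\perp\nu$,
\[
A\xi\cdot\xi=-2\bigl(\diver_TY+2Y\cdot\nabla\log\lambda\bigr)|\xi|^2-2\xi\cdot DY\xi .
\]
Off $\{H=0\}$ these relations hold up to $O(|H|)$.

Write $A\nabla H=Hb$ with $b$ bounded in $C^1$. By \eqref{eq:kernel}, $b\cdot\nabla H=-H(\Delta\zeta+\diver b)$. So $A\nu\cdot\nu=O(H^2)$. Now \eqref{eq:master} gives
\[
|\mathcal F(Y)|\le C\int|H||\nabla w||\nabla_Tu|+H^2|\nabla w|^2+w^2+|H|m .
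\]
We conclude by the Cauchy--Schwarz inequality and \eqref{eq:layer}.
\end{proof}

In the next two lemmas, $1\le s<t$ and $\ell=t-s\ge h^{1/2}$.

\begin{lemma}[Propagation]\label{lem:prop}
$D(B_s)\le C\ell^{-C}\bigl(E(B_{1/8})+\cR\bigr)$.
\end{lemma}

\begin{proof}
Let $d=((t-2h)^2-|x|^2)^+$ and $Y=d^{\,p}x_T$, with $p\ge6$. The two terms of $\mathcal F(Y)$ in which $d^{\,p}$ is differentiated are nonpositive. So Lemma~\ref{lem:law} gives
\[
2p\int d^{\,p-1}|x_T|^2\,dE\le C\int d^{\,p}\,d(E+m)+C_p\cR,
\]
with $C$ independent of $p$. Applying Lemma~\ref{lem:air} to the superlevel sets of $d$ gives $\int d^{\,p}\,dm\le2\int d^{\,p}\,dE+C_ph\delta$.

Outside $B_{1/8}$, either $|x_T|\ge1/20$ or $|H|\ge1/20$. The tilt of the second region is at most $400L(B_t)\le400\cR$. Since $d\le4$, a large fixed $p$ yields $\int d^{\,p}\,dE\le C(E(B_{1/8})+\cR)$. This bounds $E(B_{s+h})$, and Lemma~\ref{lem:air} then bounds $m(B_s)$.
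\end{proof}

\begin{lemma}[Harmonic replacement]\label{lem:replace}
There is a harmonic function $\widetilde H$ in $B_s$ with $\|\widetilde H-H\|_{C^{10}}\le C\ell^{-12}\sqrt\delta$ whose associated measures satisfy
\[
\widetilde D(B_s)\le C\ell^{-C}\delta,\qquad\widetilde L(B_s)\le C\ell^{-C}h^{1/2}\delta .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: $L$ does not concentrate on $\{H=0\}$.} Let $\eta\ge0$ be a cutoff between $B_s$ and $B_t$, and let $\beta=(H^2+\eps^2)^{3/4}-\eps^{3/2}$. This is a convex function of $H$ which vanishes at $0$. Take $\zeta=\eta\beta$ and $X=\zeta H\nu/\lambda$. Then $\phi=0$, the matrix $A$ is $O(\ell^{-1})$, and
\begin{gather*}
A\nu\cdot\nu=\eta(\beta-H\beta')+O(\ell^{-1}H^2),\qquad(A\nu)_T=O(\ell^{-1}H^2),\\
\Delta\zeta=\eta\lambda^2\beta''+O(\ell^{-2}).
\end{gather*}
The two main terms in \eqref{eq:master} have the same sign. Letting $\eps\to0$ with Fatou's lemma, we obtain
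\[
\int_{B_s}|H|^{3/2}(\partial_\nu w)^2+|H|^{-1/2}w^2\le C\ell^{-2}\delta .
\]
Hence
\begin{equation}\label{eq:hardy}
L(B_s\cap\{|H|\le6h\})\le C\ell^{-2}h^{1/2}\delta .
\end{equation}

\emph{Step 2: $v$ is almost harmonic.} Given $\phi\in C_c^\infty(B_{t-h})$, put
\[
X_0=\phi\nu/\lambda,\qquad\zeta=2\nu\cdot DX_0\nu-\diver X_0,\qquad X=X_0+\zeta H\nu/\lambda .
\]
Then $X\cdot\nabla H-\zeta H=\phi$, and $A\nu\cdot\nu=0$ on $\{H=0\}$. By \eqref{eq:master} and \eqref{eq:cacc},
\[
\Bigl|\int v\Delta\phi\Bigr|\le C\|\phi\|_{C^3}\Bigl(\delta+\int_{B_{t-h}}\bigl(|H||\nabla w|+|\nabla_Tu|\bigr)|\nabla w|\Bigr)\le C\|\phi\|_{C^3}h^8\sqrt\delta .
\]
So the radial mollification $v_h=v*\varphi_h$ satisfies $|\Delta v_h|\le Ch^2\sqrt\delta$ in $B_{t-2h}$. Let $g$ be the harmonic function in $B_{t-3h}$ with boundary values $v_h$. Then $|g-v_h|\le Ch^2\sqrt\delta$, and so $\|g\|_{L^2}\le C\sqrt\delta$. We set $\widetilde H=H+g$. The $C^{10}$ bound follows from interior estimates. Also
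\[
\widetilde E(B_s)\le2E(B_s)+C\|g\|^2_{C^1(B_s)}\int_{B_s}|\nabla u|^2\le C\ell^{-C}\delta .
\]

\emph{Step 3: the new error.} Let $\widetilde w=u-|\widetilde H|$. By \eqref{eq:layer}, $v$ is harmonic and equals $v_h$ where $|H|>5h$. On $B_s\cap\{|H|\ge6h\}$ we have $\widetilde w=\pm(v-g)$, so $|\widetilde w|+|\nabla\widetilde w|\le Ch\sqrt\delta$ there. On the rest of $B_s$ we use
\[
|\widetilde w|\le|w|+|g|,\qquad
|\widetilde H||\nabla\widetilde w|\le|H||\nabla w|+C\|g\|_{C^1(B_s)}(1+|\nabla w|).
\]
The second bound holds also where $H$ and $\widetilde H$ differ in sign, because there $|\widetilde H|\le|g|$. The estimate for $\widetilde L$ follows from \eqref{eq:hardy} and \eqref{eq:cacc}.
\end{proof}

We can now choose a reference function for which all errors are small compared with the tilt. Below, $o(1)$ tends to zero as $\Lambda\to\infty$, at a rate depending only on $C_0$ and $\gamma$.

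\begin{proposition}\label{prop:local}
Let $H_0$ be harmonic in $B_2$ with $\|H_0-x_1\|_{C^{10}}\le10^{-4}$, and suppose that $D(B_2)\le\Lambda^{-\gamma}$ relative to $H_0$. Then there is a reference function $H$ on $B_{3/2}$, with $\|H-H_0\|_{C^{10}}=o(1)$, for which the following hold with $E_0=E(B_{1/8})$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $D(B_1)\le CE_0\le C\Lambda^{-\gamma/2}$ and $L(B_1)\le o(1)E_0$.
\item $m(O)\le2E(O^{o(1)})+o(1)E_0$ for all Borel sets $O\subset B_1$.
\item $|\mathcal F(Y)|\le o(1)E_0\|Y\|_{C^5}$ for all $Y\in C^5_c(B_1)$ with $Y\cdot\nabla H=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the preceding lemmas with $\gamma/2$ in place of $\gamma$. Let
\[
\sigma=10^{-3},\qquad t_j=\tfrac32+2^{-j-1},\qquad\delta_0=\Lambda^{-\gamma},\qquad\delta_{j+1}=\delta_j^{1+\sigma}.
\]
For any fixed $C$ and large $\Lambda$, we have $C^{j+1}\le\delta_j^{-\sigma/10}$ for all $j$.

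Suppose that $D(B_{t_j})\le\delta_j$ relative to $H_j$. Lemma~\ref{lem:replace} gives $H_{j+1}$ on the ball of radius $(t_j+t_{j+1})/2$, where it satisfies
\[
D\le\delta:=C^{j+1}\delta_j,\qquad L\le C^{j+1}\delta_j^{1+1/200}.
\]
The corrections $H_{j+1}-H_j$ have $C^{10}$ norms with sum $o(1)$, so $H_{j+1}$ is a reference function. For this function and this $\delta$, we have $\cR\le\delta_j^{1+2\sigma}$. Lemma~\ref{lem:prop} gives
\[
D(B_{t_{j+1}})\le\delta_j^{-\sigma/10}\bigl(E(B_{1/8})+\delta_j^{1+2\sigma}\bigr).
\]
If $D(B_{t_{j+1}})\le\delta_{j+1}$, we continue. Otherwise we stop and take $H=H_{j+1}$. In that case $E_0\ge\delta_j^{1+3\sigma/2}$, so $\cR\le o(1)E_0$. Then (i) follows from Lemma~\ref{lem:prop} with $s=1$ and $t=3/2$. Parts (ii) and (iii) follow from Lemmas~\ref{lem:air} and~\ref{lem:law}.

If we never stop, then $H_j$ converges to a reference function $H$ with $u=|H|$ in $B_{3/2}$, and all the claims are trivial.
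\end{proof}

\section{The Stokes conjecture without topological assumptions}

\begin{proof}[Proof of Theorem~\ref{thm:II}\textup{(i)}]
A planar solution extends to a solution in $\R^3$ independent of $y$, and (b) is preserved. So we may assume $n=3$ and $x^0=0$. Let $H_*=a\rho^N\sin N\theta$ and $k=2N+1$. Fix an open nodal half plane $\Pi=\{\theta=j\pi/N,\ \rho>0\}$, $0<j<N$, with coordinates $(y,\rho)$.

\emph{Step 1: local reference functions.} For $z\in\Pi$ let $B^z=B_{\kappa_0\rho(z)}(z)$, where $\kappa_0=\kappa_0(N)$ is small. Map $B^z$ to $B_1$ and normalize $u$ so that $\nabla H_*(z)$ becomes $e_1$. We are then in the setting of Section~\ref{sec:sheet}, with $\Lambda$ comparable to $\rho(z)^{3-2N}$. By (b), \eqref{eq:airrate}, and \eqref{eq:cacc} on a larger ball, the excess $D(B_2)$ relative to $H_*$ is at most a fixed negative power of $\Lambda$. This holds for all small $z$ in any cone $|z|\le C\rho(z)$.

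Let $H^z$ be the function given by Proposition~\ref{prop:local}, and let $\cT(z)=\int_{B^z}|\nabla_Tu|^2$ be its tilt, both in the original variables. Put
\[
u^r=r^{-N}u(r\,\cdot),\qquad H_r^z=r^{-N}H^{rz}(r\,\cdot),\qquad\cT_r(z)=r^{-k}\cT(rz).
\]
As $r\to0$, we have $H_r^z\to H_*$ in $C^{10}(B^z)$, locally uniformly in $z\in\Pi$. Let $z_0\in\Pi$ be the point with $y=0$ and $\rho=1$. By Proposition~\ref{prop:local}(i), for some $\gamma_1>0$,
\begin{equation}\label{eq:upper}
\cT_r(z_0)\le Cr^{\gamma_1}.
\end{equation}

\emph{Step 2: compatibility.} On $B^z\cap B^{z'}$ the function $g=H_r^z-H_r^{z'}$ is harmonic, and
\[
|g|\,|H_r^z+H_r^{z'}|\le C\bigl|u^r-|H_r^z|\bigr|+C\bigl|u^r-|H_r^{z'}|\bigr| .
\]
The integral of $|H_r^z+H_r^{z'}|^{-2/3}$ is bounded. So H\"older's inequality and Proposition~\ref{prop:local}(i) give $(\int|g|^{1/2})^4\le o(1)(\cT_r(z)+\cT_r(z'))$. By interior estimates, the same bound holds for $|\nabla g|^2$ on compact subsets of the overlap. It therefore holds for the squared $L^2$ distance between the two tangential gradients of $u^r$ on such subsets.

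If $|z-z'|\le\kappa_0\rho(z)/2$, then $\frac18B^{z'}\subset\frac34B^z$. For small $r$, Proposition~\ref{prop:local}(i) now gives the Harnack inequality
\begin{equation}\label{eq:harnack}
\cT_r(z')\le C\,\cT_r(z),
\end{equation}
with $C$ independent of $z$. Hence $\cT_r(z_0)$ is either zero for all small $r$ or positive for all small $r$. We assume the latter and derive a contradiction.

\emph{Step 3: the limiting balance law.} Take any sequence $r\to0$. On each $B^z$ consider the measure $\nabla_Tu^r\otimes\nabla_Tu^r$ and the measure $m$ of $u^r$, both divided by $\cT_r(z_0)$. By Step 2, along a subsequence they converge to measures $e$ and $\bar m$ which do not depend on $z$. Let $\bar E=\operatorname{tr}e$.

By Proposition~\ref{prop:local}(i) and (ii), $e$ is a positive semidefinite tangential matrix measure on $\Pi$, and
\[
0\le\bar m\le2\bar E,\qquad\bar E(B^{z_0})\ge c>0 .
\]
Let $Y\in C_c^\infty(\Pi\cap B^z)$ be tangent to $\Pi$. Extend it to $B^z$, project it orthogonally to $\nabla H_r^z$, and use Proposition~\ref{prop:local}(iii). On $\Pi$, the slope $|\nabla H_*|$ is proportional to $\rho^{N-1}$ and $Q$ is proportional to $\rho$. With a partition of unity we obtain, for all tangent fields $Y\in C_c^\infty(\Pi)$,
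\begin{equation}\label{eq:balance}
\int_\Pi\diver Y\,d\bar E+DY:de+\frac{Y\cdot e_\rho}{\rho}\,d\sigma=0,\qquad
\sigma=2(N-1)\bar E-\bigl(N-\tfrac32\bigr)\bar m .
\end{equation}
The bound $0\le\bar m\le2\bar E$ gives
\begin{equation}\label{eq:sigma}
\bar E\le\sigma\le2(N-1)\bar E .
\end{equation}

\emph{Step 4: no force acts along the edge.} Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,2]$ and to $0$ on $[3,\infty)$. Let $\psi$ be smooth and nondecreasing, zero near $0$ and equal to $1$ on $[1,\infty)$. Take $Y=\varphi e_\rho$ with $\varphi=\psi(\rho)\vartheta(\rho)\vartheta(|y|-\rho)$. Then \eqref{eq:balance} reads
\[
\int\varphi_\rho\,d(\bar E+e_{\rho\rho})+\varphi_y\,de_{y\rho}+\frac\varphi\rho\,d\sigma=0 .
\]
For $\rho\le2$ we have $\varphi_\rho\ge|\varphi_y|$. Since $|e_{y\rho}|\le\bar E$, the first two terms have a nonnegative sum there. The rest of the support lies in $K=\{|y|\le6,\ 2\le\rho\le3\}$. Use the lower bound in \eqref{eq:sigma} and let $\psi$ increase to $1$. Since \eqref{eq:balance} is invariant under dilations, we get
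\begin{equation}\label{eq:edge}
\bar E(B_\tau)\le\tau\int_{B_\tau}\frac{d\bar E}\rho\le C\bar E(\tau K)<\infty\qquad\text{for all }\tau>0 .
\end{equation}

\emph{Step 5: monotonicity.} Let $\phi\ge0$ be smooth, nonincreasing, and zero for large arguments. Take $Y=x\,\phi(|x|)\psi(\rho/\eps)$ in \eqref{eq:balance}. The terms containing $\psi'$ are bounded by $C\int d\bar E/\rho$ over a bounded part of $\{\rho<\eps\}$. They tend to zero by \eqref{eq:edge}. Thus
\[
\int\bigl(3\phi+|x|\phi'\bigr)\,d\bar E+\frac{\phi'}{|x|}\,(x\otimes x):de+\phi\,d\sigma=0 .
\]
The middle term is nonpositive. By the upper bound in \eqref{eq:sigma}, $\int(k\phi+|x|\phi')\,d\bar E\ge0$. This means that $\tau^{-k}\bar E(B_\tau)$ is nonincreasing in $\tau$.

The set $\tau K$ is covered by balls $B^z$ which are joined to $\tau z_0$ by chains as in \eqref{eq:harnack}. The number of balls and the lengths of the chains do not depend on $\tau$. For $\tau<1$, we conclude that
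\[
c\le2^{-k}\bar E(B_2)\le C\tau^{-k}\bar E(\tau K)
\le C\liminf\frac{\tau^{-k}\cT_r(\tau z_0)}{\cT_r(z_0)}
=C\liminf\frac{\cT_{\tau r}(z_0)}{\cT_r(z_0)} .
\]
The sequence was arbitrary. So there is $c_1>0$ such that, for each $\tau<1$, we have $\cT_{\tau r}(z_0)\ge c_1\cT_r(z_0)$ for all small $r$. Choose $\tau$ with $\tau^{\gamma_1}<c_1$. Iteration then contradicts \eqref{eq:upper}.

\emph{Step 6: conclusion.} Thus $\cT_r(z_0)=0$ for small $r$. By \eqref{eq:harnack} and Proposition~\ref{prop:local}(i), $u=|H^z|$ in $B^z$ for all small $z\in\Pi$ in any fixed cone. This holds for each nodal half plane.

At the points of $\{x_3>\kappa|x|\}$ whose distance from these half planes is at least $\kappa_0\rho/4$, we apply Lemma~\ref{lem:noair} to $\pm H_*$ after rescaling. Its hypothesis on $\nabla Q$ holds because $|\sin N\theta|\le N\sin\theta$, that is, $|H_*|\le x_3|\nabla H_*|$. So $u$ is positive and harmonic at those points when $|x|$ is small.

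The functions $H^z$ and $\sgn(H_*)u$ agree on overlaps, and they define a harmonic function $H$ with $u=|H|$. By (b) and interior estimates, $r^{-N}H(r\,\cdot)\to H_*$ in $C^1$ on compact subsets of $\{x_3>0\}$. Hence, near $0$ in the cone, $H$ has no critical points, and it changes sign if $\kappa<\sin(\pi/N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}\textup{(ii)}]
If (b) holds at some point, then by (i) the set $\Gamma$ contains a piece of smooth hypersurface with fluid on both sides. This contradicts \eqref{eq:weak}. The remaining assertions follow from Theorem~\ref{thm:I}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}\textup{(iii)}]
We work with $u_r$ in the annulus $\{1/4<|x|<4\}$. By uniform convergence and Lemma~\ref{lem:basic}(iii), its free boundary converges to the two Stokes rays, and $u_r$ vanishes outside a shrinking neighborhood of the wedge.

We first show that $u_r$ is a viscosity solution there. At a free boundary point $z$, consider
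\[
\Phi(s)=s^{-2}\int_{B_s(z)}\bigl(|\nabla u_r|^2+x_2\chi_{\{u_r>0\}}\bigr)-s^{-3}\int_{\partial B_s(z)}u_r^2 .
\]
By \cite[Theorem 3.5(i) and Lemmas 4.1--4.2]{VW11}, the function $\Phi(s)+Cs$ is nondecreasing, its limit at $0$ is $\pi z_2$ times the Lebesgue density of the fluid at $z$, and the blow-ups at $z$ are $1$-homogeneous. For $\US$, at a point of a ray, $\Phi(s)=\pi z_2/2+O(s)$. Fix a small $s$ and let $r\to0$. It follows that the density is at most $3/4$ at all free boundary points in the annulus. It is positive by Lemma~\ref{lem:basic}(iii).

Let $(v,\chi_0)$ be a blow-up at $z$, so that $\diver T(v)+z_2\nabla\chi_0=0$. Since $\chi_0$ is not constant, $v\ne0$. By homogeneity, $v$ is linear and positive on a half plane. On the opposite half plane $v$ is linear and $\chi_0$ is constant, hence both vanish. The jump condition gives $v=\sqrt{z_2}\,(x\cdot e)^+$ for a unit vector $e$. As this holds for every blow-up, the Bernoulli condition holds in the viscosity sense.

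De Silva's theorem \cite[Theorem 1.1]{DS11} states that a viscosity solution with nearly constant coefficient, trapped between two nearby translates of a half plane solution, has a $C^{1,\alpha}$ free boundary with uniform bounds. It applies on small balls along the rays. So in $\{1/2<|x|<2\}$ the free boundary of $u_r$ consists of two uniformly $C^{1,\alpha}$ graphs over the rays, and $u_r$ grows linearly away from them.

By (a) and the Lipschitz bound, $\|u_r-\US\|_{L^\infty(B_4)}$ is at most a positive power of $r$. The same then holds for the distance between the graphs and the rays and, by interpolation, for their distance in $C^{1,\alpha/2}$. Letting $r$ vary gives two graphs which are $C^{1,\gamma'}$ up to $x^0$. In particular $x^0$ is isolated in $\mathcal S^u$. Since $\mathcal S^u$ is relatively closed, the last assertion follows from (ii).
\end{proof}

\end{document}
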